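\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\NS}{{\rm NS}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\eps}{\varepsilon}

\title[Almost all Salem numbers on one K3 surface]{Elliptic fibrations and K3 surfaces realizing almost all Salem numbers}
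\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study which Salem numbers are dynamical degrees of automorphisms of one fixed K3 surface. Using an elliptic fibration and a double plane involution, we show that a positive proportion of all Salem numbers of each even degree from $4$ to $\rho-3$ occur. For suitable surfaces the proportion is one. With finitely many exceptions, every singular K3 surface realizes almost every Salem number of each even degree from $4$ to $16$. In large characteristic, the supersingular K3 surface of Artin invariant one does so up to degree $18$, and no K3 surface in characteristic $\ne2,3$ does so in a higher degree.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a projective K3 surface over an algebraically closed field, with N\'eron--Severi lattice $\NS(X)$ of rank $\rho(X)$. The {\it dynamical degree} $\lambda(f)$ of $f\in\Aut(X)$ is the spectral radius of $f^*$ on $\NS(X)$, and $\log\lambda(f)$ is the {\it entropy} of $f$. The number $\lambda(f)$ is $1$ or a Salem number of degree at most $\rho(X)$.

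Esnault, Oguiso and Yu \cite{EOY14} and Yu \cite{Yu18} used elliptic fibrations to find the largest degree of the Salem numbers which occur on a given $X$. Here we ask which Salem numbers occur. For even $d\ge4$ put
$$\delta_d(X):=\liminf_{T\to\infty}\frac{\#\{\text{Salem numbers }\lambda(f)\le T\text{ of degree }d,\ f\in\Aut(X)\}}{\#\{\text{Salem numbers }\lambda\le T\text{ of degree }d\}}.$$
The denominator counts all Salem numbers of degree $d$, with no arithmetic condition. Our main results are Theorems \ref{thm:positive}, \ref{thm:singular} and \ref{thm:super}. Elliptic fibrations are not required to have a section.

\begin{theorem}\label{thm:positive}
Let $X$ be a K3 surface in characteristic $\ne2,3$ which has an ample class of square $2$ and an elliptic fibration with only irreducible fibers. Then $\delta_d(X)>0$ for every even $d$ with $4\le d\le\rho(X)-3$.
\end{theorem}

A complex K3 surface is called {\it singular} if its Picard number is $20$. For these surfaces much more is true:

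\begin{theorem}\label{thm:singular}
For all but finitely many singular K3 surfaces $X$, one has $\delta_d(X)=1$ for $d=4,6,\dots,16$.
\end{theorem}

Thus almost every Salem number of these degrees is realized on one and the same surface. In positive characteristic we reach the best possible range of degrees. Let $X(p)$ be the supersingular K3 surface of Artin invariant one in characteristic $p$.

\begin{theorem}\label{thm:super}
For every sufficiently large prime $p$, one has $\delta_d(X(p))=1$ for $d=4,6,\dots,18$.
\end{theorem}

Indeed, every K3 surface $X$ in characteristic $\ne2,3$ has $\delta_{20}(X)<1$ and $\delta_{22}(X)=0$ (Proposition \ref{prop:sharp}). The closest earlier results are the following.

\begin{theorem}\label{thm:known}
\begin{itemize}
\item[(1)] The smallest Salem numbers of degrees $2,4,6,8,10,18$ occur on complex projective K3 surfaces (\cite{Mc16}).
\item[(2)] Every Salem number of degree at most $20$ has a power which occurs on a complex projective K3 surface (\cite{Br20}).
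\item[(3)] Every Salem number of degree $4,6,8,12,14,16$ or $20$ occurs on a non-projective complex K3 surface (\cite{BF21}, \cite{Ta23}).
\item[(4)] On each supersingular K3 surface in odd characteristic, some Salem number of degree $22$ occurs (\cite{EOY14}, \cite{Yu18} and the references there).
\end{itemize}
\end{theorem}

In (1)--(3) the surface is built from the Salem number, and in (4) only the degree is controlled. The difficulty with a fixed surface is that the $(-2)$-curves make $\Aut(X)$ a subgroup of infinite index in ${\rm O}(\NS(X))$, so the arithmetic theory of lattices does not decide which polynomials occur. For a fixed arithmetic hyperbolic orbifold, the question of the proportion was raised in \cite{BLMT}.

We compose an automorphism $D$ with the translations of the elliptic fibration. The characteristic polynomial is then a quadratic function of the translation. A single $D$ yields a set of density zero. We therefore average over a large family of $D$, and show by the circle method that different members yield almost independent sets. The use of a family of quadratic forms inside a thin group goes back to Sarnak \cite{Sa07} and Bourgain--Kontorovich \cite{BK14}. Kontorovich and Zhang \cite{KZ22} obtained a density one theorem for traces in subgroups of ${\rm SL}_2(\Z)$ with a cusp. These works prescribe one integer, whereas we prescribe all coefficients of a polynomial. Interlacing, which we use at the real place, is a standard source of Salem numbers (\cite{MS12}).

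Section \ref{sec:last} treats degrees $20$ and $22$, and records what is left open.

\section{Preliminaries on K3 surfaces and elliptic fibrations}\label{sec:k3}

In this section we collect the automorphisms that we need. A {\it root} is a vector of square $-2$. We write $U$ for the hyperbolic plane, take $E_8$ negative definite, and put $L_\ell=L\otimes\Z_\ell$.

\subsection{K3 surfaces}\label{ss:k3}
The characteristic is assumed to be different from $2,3$. We use the following standard facts.
\begin{itemize}
\item[(a)] The image of $\Aut(X)$ has finite index in the group of isometries of $\NS(X)$ preserving the ample cone (\cite{PS71}, \cite[Theorem 6.1]{LM18}).
\item[(b)] If $X$ is complex or supersingular, such an isometry comes from $\Aut(X)$ whenever it is trivial on $\NS(X)^*/\NS(X)$ (\cite{PS71}, \cite{Og83}).
\item[(c)] An ample class $h$ with $h^2=2$ makes $X$ a double plane (\cite{SD74}). The covering involution acts on $\NS(X)$ by $\iota(a)=(a,h)h-a$.
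\item[(d)] If $X$ is singular or $X=X(p)$, then $\NS(X)\simeq U\oplus E_8^2\oplus L_0$. In the first case $L_0$ is the negative of the transcendental lattice, and only finitely many $X$ have a given discriminant (\cite{SI77}). In the second case $L_0$ is a maximal order in the quaternion algebra ramified at $p$ and $\infty$, with $(a,a)=-2\,{\rm Nrd}(a)$ (\cite{RS78}).
\end{itemize}

\subsection{Elliptic fibrations}
Elliptic fibrations correspond to primitive nef isotropic classes $e$. All fibers are irreducible if and only if $e^\perp$ contains no root. For $v\in e^\perp$, the {\it Eichler transformation}
$$u_e(v)a=a+(a,e)v-(a,v)e-\tfrac12(v,v)(a,e)e$$
depends additively on the class of $v$ in $e^\perp/e$. It is an isometry with trivial spinor norm. For integral $v$ it is integral and trivial on the discriminant group.

\begin{lemma}\label{lem:eichler}
If $e$ is nef and $e^\perp$ contains no root, then $u_e(v)$ preserves the ample cone for all $v\in\NS(X)\cap e^\perp$.
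\end{lemma}

\begin{proof}
If $a^2>0$ and $a$ is orthogonal to a root $b$, then $(e,b)^2a^2\le2(e,a)^2$. Hence the connected subset $\{a^2>2(e,a)^2\}$ of the positive cone meets no wall. It contains ample classes and is stable under $u_e(v)$.
\end{proof}

\begin{lemma}\label{lem:classes}
Let $X$ be as in {\rm(d)}, with $|\det L_0|$ sufficiently large. Then there are an ample class $h$ of square $2$ and classes $e,\tilde e$ of elliptic fibrations with irreducible fibers such that
$$(h,e)=3,\qquad(h,\tilde e)=4,\qquad(e,\tilde e)=5.$$
For each prime $\ell$ there is a decomposition $\NS(X)_\ell=U^9\oplus(L_0)_\ell$ in which $h,e,\tilde e$ lie in the first two copies of $U$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the lattice with basis $h,e,\tilde e$ and these products. It has signature $(1,2)$ and determinant $70$, and it embeds primitively in $U\oplus E_8^2$ (\cite[Corollary 1.12.3]{Ni79}). Its complement in $\NS(X)$ is $L_1\oplus L_0$, with $L_1$ a fixed lattice of rank $15$. The products of local representation densities of $L_1\oplus L_0$ are bounded in terms of $L_1$. So by Siegel's formula, the average over its genus of the number of vectors of a fixed nonzero square is $O(|\det L_0|^{-1/2})$. Some lattice in this genus therefore has no nonzero vector of square $\ge-2\cdot70^2$. Glue it to $\Theta$. The result is in the genus of $\NS(X)$, hence isometric to it (\cite[Corollary 1.13.3]{Ni79}). We obtain an embedding $\Theta\subset\NS(X)$, locally isomorphic to the first one, such that each vector outside $\Theta$ projects to a vector of square $<-2$ in $\Theta^\perp\otimes\Q$.

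Let $b$ be a root with $(b,h)(b,e)\le0$. Its projection to $\Q h+\Q e$ has square $\le0$, so its component orthogonal to $h,e$ has square $\ge-2$. Thus $b\in\Theta$. The component of $\tilde e$ orthogonal to $h,e$ has square $-70/9$, so $b=ih+je$. Then $i(i+3j)=-1$, which is impossible. The same argument applies to $\tilde e$, with $-70/16$ and $i(i+4j)=-1$. After applying $\pm1$ and the Weyl group, $h$ is ample, and $e,\tilde e$ are nef and orthogonal to no root.

Finally, $\Theta_\ell$ is the sum of $U$ and a line, and every primitive vector of $U^8$ can be moved into one copy of $U$.
\end{proof}

\section{Preliminaries on Salem numbers and characteristic polynomials}\label{sec:salem}

\subsection{Salem numbers}\label{ss:salem}
Write $d=2m$ and $r=m-1\ge1$. A monic reciprocal polynomial of degree $2m$ is $S(x)=x^mR(y)$, where $y=x+x^{-1}$ and $R$ is monic of degree $m$. It is a {\it Salem polynomial} if it is integral and irreducible, and $R$ has one root $>2$ and $r$ roots in $(-2,2)$. Its largest root is then a {\it Salem number}.

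Identify real polynomials of degree $\le r$ with $\R^m$, and put $\widetilde R=(R-y^m)/T$ and
$$\sR=\Big\{-s\prod_{i=1}^r(y-\alpha_i)\ :\ 0<s<1,\ -2<\alpha_1<\dots<\alpha_r<2\Big\}.$$
If $R$ belongs to a Salem number $\le T$, then $\widetilde R$ is within $O(1/T)$ of $\sR$. Conversely, let $R$ be integral with $\widetilde R$ in a fixed compact subset of $\sR$. For large $T$, Kronecker's theorem shows that $R$ belongs to a Salem number $\le T$ unless $S$ has a cyclotomic factor, which happens for $O(T^{m-1})$ polynomials. So, up to $o(T^m)$ exceptions, the Salem numbers $\le T$ of degree $2m$ correspond to the integral $R$ with $\widetilde R\in\sR$. There are $\sim{\rm vol}(\sR)T^m$ of them (cf.\ \cite{GG20}).

\subsection{Characteristic polynomials}\label{ss:setting}
We fix the following data:
\begin{itemize}
\item an even lattice $L$ of signature $(1,\rho-1)$, with $k:=\rho-2m\ge3$;
\item a primitive isotropic $e\in L$, and $h\in L$ with $h^2=2$ and $(e,h)>0$;
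\item a lattice $\Lambda$ of full rank in $W:=\langle e,h\rangle^\perp\subset L\otimes\Q$;
\item a group $A\subset{\rm O}(L)$ which preserves the positive cone and contains $u(\Lambda)$ and $\iota$, where $u=u_e$ and $\iota(a)=(a,h)h-a$;
\item a rational orthogonal decomposition $W=W'\oplus W''$ with $\dim W'=2r+1$.
\end{itemize}
We identify $W$ with $e^\perp/e$. Put $n=\dim W=2r+k$, $|v|^2=-(v,v)$, $c_0=(e,\iota e)$, $e'=\iota e/c_0$ and
$$V'=\langle e,e'\rangle\oplus W',\qquad L'=L\cap V',\qquad\Lambda'=\Lambda\cap W'.$$
For $v\in W$ we write $v=v_1+v_2$ with $v_1\in W'$ and $v_2\in W''$. Let $G=\iota\cdot\SO(V')$ be the variety of isometries which are $-1$ on $W''$ and have determinant $1$ on $V'$. We work over fields of characteristic $0$ or $\ell>w_0$. Here $w_0$ is a large constant such that, in particular, $L_\ell=\Z_\ell e\oplus\Z_\ell e'\oplus\Lambda'_\ell\oplus(\Lambda\cap W'')_\ell$ is unimodular for $\ell>w_0$.

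An isometry $D$ preserving $V'$, with $c=c(D):=(e,De)\ne0$, is uniquely a product
$$D=u(v')\,s\,u(v''),\qquad v',v''\in W',\quad se=ce',\quad se'=e/c,\quad s|_W=M\in{\rm O}(W).$$
We call $(c,M,v'')$ the {\it data} of $D$. The data of $\iota$ are $(c_0,-1,0)$.

\begin{lemma}\label{lem:formula}
For $D\in G$ and $v\in W$ put $\gamma=Du(v)$. There are a polynomial $Z=Z_D=c(D)y^r+\cdots$ and a monic polynomial $R=F_D(v)$ of degree $m$, whose coefficients are regular functions of $D$ and of $(D,v)$ respectively, such that with $S=x^mR(y)$
\begin{equation}\label{eq:char}
\det(x-\gamma)=(x-1)(x+1)^{k-1}S,\qquad(e,(x-\gamma)^{-1}e)=\frac{(x+1)x^rZ(y)}{(x-1)S}.
\end{equation}
They are integral for $D\in A$ and $v\in\Lambda$. The map $F_D$ is quadratic, and
\begin{equation}\label{eq:shift}
F_D(v)=F_D(v_1)+\tfrac12(v_2,v_2)Z.
\end{equation}
If $c\ne0$, then with $z=v+v'+v''$ and $Y=M+M^{-1}$,
\begin{equation}\label{eq:R}
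R=(y+2)Z\cdot\Big(\frac1c+\frac12\big((y-Y)^{-1}z,z\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $D$ general. Then $\gamma$ is conjugate under $u(W)$ to $u(z)s$, which acts by
$$e\mapsto c\big(e'+z-\tfrac12(z,z)e\big),\qquad e'\mapsto e/c,\qquad a\mapsto Ma-(Ma,z)e\quad(a\in W).$$
Let $P=\det(x-M)$. Taking the Schur complement at the coordinate $e$ gives
$$\det(x-\gamma)=P\cdot\Big(x^2-1+\frac{cx}2\big((x+M)(x-M)^{-1}z,z\big)\Big)$$
and $(e,(x-\gamma)^{-1}e)=cP/\det(x-\gamma)$. The symmetric part of $(x+M)(x-M)^{-1}$ is $(x-x^{-1})(y-Y)^{-1}$. Since $M$ is $-1$ on $W''$ and has determinant $-1$ on $W'$, we can write $cP=(x+1)^kx^rZ(y)$. The formulas follow. Regularity and integrality follow from \eqref{eq:char}, by division by monic polynomials.
\end{proof}

We set
$$\Delta(D)=c\,Z(2)Z(-2)\,{\rm disc}(Z),\qquad\delta(D,v)=R(-2)\,\Res(R,Z),$$
where $\Res(R,Z)$ is the product of the values of $Z$ at the roots of $R$. Suppose that $\Delta(D)\ne0$, and let $K$ be the \'etale algebra generated by a root $\theta$ of $Z$. Then $W=W_-\oplus W_0$, where $W_-=\ker(M+1)$ has dimension $k$, and $W_0$ is free of rank $2$ over $K$, with $\theta$ acting as $Y$. Formula \eqref{eq:R} is equivalent to
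\begin{equation}\label{eq:split}
R(-2)=\tfrac12Z(-2)(z_-,z_-),\qquad R(\theta)=\sN(z_0),
\end{equation}
where $\sN$ is a nondegenerate binary quadratic form over $K$. The same holds over $\Z_\ell$ for odd $\ell$, with unimodular forms, if $\Lambda_\ell$ is unimodular, $M,v',v''$ are integral, and $\Delta(D)$ is a unit.

\begin{lemma}\label{lem:submersion}
If $\delta(D,v)\ne0$, then $F_D$ is a submersion at $v$.
\end{lemma}

\begin{proof}
The traces of $\gamma,\dots,\gamma^m$ are coordinates on the space of $R$. The derivative of ${\rm tr}\,\gamma^j$ in the direction $a\in W$ is $j((\gamma^{-j}-\gamma^j)e,a)$. A linear relation among these gives a nonzero $\phi=\sum_{j\le m}c_j(x^{-j}-x^j)$ with $\phi(\gamma)e\perp W$. Also $\phi(\gamma)e\perp e$, so $\phi(\gamma)e=\alpha e$. By \eqref{eq:char} and $\delta\ne0$, the polynomial $S$ divides the minimal polynomial of the vector $e$. Hence it divides $x^m(\phi-\alpha)$, and by symmetry $x^m(\phi+\alpha)$. So $\alpha=0$, and the antireciprocal polynomial $x^m\phi$ is a constant multiple of the reciprocal polynomial $S$. This is absurd.
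\end{proof}

\begin{lemma}\label{lem:codim}
The closed set $\sB=\{D\in G:\delta(D,\cdot)\equiv0\}$ has codimension at least $2$.
\end{lemma}

\begin{proof}
It suffices to work over $\C$. Identify $G$ with $\SO(V')$ by restriction. By \eqref{eq:split}, both $\Delta$ and $\delta(\cdot,0)$ vanish on $\sB$.

Let $\gamma\in\SO(V')$ have distinct eigenvalues. In a suitable eigenbasis, an isotropic vector $ge$ has coordinates with $a_0^2=-2\sum_{i=1}^ma_ia_{-i}$. The function $(ge,(x-\gamma)^{-1}ge)$ depends linearly and injectively on the $m$ products $a_ia_{-i}$. So $g\mapsto Z_{g^{-1}\gamma g}$ is an equidimensional map to the space of all $Z$ of degree $\le r$. On this space $\delta$ is a nonzero multiple of $\prod Z(y_i)$, for fixed $y_i\ne\pm2$, and thus has no factor in common with $\Delta$. Hence $\sB$ has codimension at least $2$ in the conjugacy class of $\gamma$.

A divisorial component of $\sB$ would therefore be a component of the divisor of elements with a repeated eigenvalue, and so be stable under conjugation. It is also stable under right translation by $u(W')$. The conjugates of $u(W')$ generate $\SO(V')$, a contradiction.
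\end{proof}

The last lemma of this section lets us prescribe $M$. Let $\tau_z$ denote the reflection in $z$.

\begin{lemma}\label{lem:step}
\begin{itemize}
\item[i)] Let $D$ have data $(c,M,v'')$, let $b\in W'$, and suppose that $z=v''+b$ is anisotropic. Then $Du(b)\iota$ has data
$$\Big(\tfrac12cc_0|z|^2,\ -M\tau_z,\ -\frac{2z}{c_0|z|^2}\Big).$$
\item[ii)] Let $\ell$ be large in terms of $m$, let $W_0$ be a nondegenerate quadratic space of dimension $2r$ over $\F_\ell$, and let $R\in\F_\ell[y]$ be monic of degree $m$. Then some element of $\SO(W_0)$ has characteristic polynomial $x^rZ(y)$ with $Z$ irreducible and prime to $(y^2-4)R$.
\end{itemize}
\end{lemma}

\begin{proof}
Part i) is a direct computation of $s\,u(z)\iota$. For ii), $\SO(W_0)$ contains either $\F_{\ell^r}^\times$ or the norm one group of $\F_{\ell^{2r}}/\F_{\ell^r}$. For an element $\xi$ of this group, $Z$ is the characteristic polynomial of $\xi+\xi^{-1}\in\F_{\ell^r}$. This element takes at least $(\ell^r-1)/2$ values. We only have to avoid the proper subfields and $m+2$ further values.
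\end{proof}

\section{Two counting results}\label{sec:count}

In this section we prove Propositions \ref{prop:circle} and \ref{prop:family}. The first compares the values of $F_D$ and $F_{D'}$. The second constructs the family of $D$ over which we average.

\subsection{A system of quadratic equations}
Identify $\Lambda$ with $\Z^n$. In this subsection $C$ denotes a constant depending only on $\rho$, which may change from line to line.

\begin{proposition}\label{prop:circle}
There is $\eta_0=\eta_0(\rho)>0$ with the following property. Let $H,N\ge2$. Let $D,D'\in A\cap G$ satisfy $\Delta(D)\Delta(D')\ne0$, with $Z_D,Z_{D'}$ irreducible over $\Q$ and not proportional. Put
$$Q(v,v')=F_D(a+q_*v)-F_{D'}(a'+q_*v'),$$
where $a,a'\in\Lambda$, the integer $q_*>0$ is even, and $D,D',a,a',q_*$ have height at most $H$. Let $\varphi$ be a smooth function supported in $[-H,H]^{2n}$, with derivatives of order $\le2n$ bounded by $H$. Suppose that at each point of its support the Jacobian of $Q_N(\mathbf x)=N^{-2}Q(N\mathbf x)$ has an $m\times m$ minor of absolute value at least $1/H$. Then
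$$\sum_{\mathbf x\in\Z^{2n},\ Q(\mathbf x)=0}\varphi(\mathbf x/N)=N^{2n-2m}\big(\mathfrak S\mathfrak J+O(H^CN^{-\eta_0})\big).$$
Here $\mathfrak S$ is the product of the $\ell$-adic densities of $Q=0$, and $\mathfrak J$ is the density at $0$ of the image of $\varphi\,d\mathbf x$ under $Q_N$.
\end{proposition}

\begin{proof}
Let $f(\beta)=\sum\varphi(\mathbf x/N)\exp(2\pi i\,\beta(Q(\mathbf x)))$, where $\beta\in[0,1]^m$ is viewed as a linear form on polynomials of degree $\le r$. Let $\mathfrak m(P)$ be the set of $\beta$ which are not within $P/N^2$ of a rational point of denominator $\le P$. The main point is that, for $1\le P\le N$,
\begin{equation}\label{eq:minor}
\int_{\mathfrak m(P)}|f|\ll_\eps H^CN^{2n-2m+\eps}P^{-1/(40r)}.
\end{equation}

{\it Step 1: Diophantine approximation.} Let $\sO$ be an order of discriminant $\le H^C$ in a totally real field $K$ of degree $g\le r$. Give $K_\R=\R^g$ the sup norm, so that distinct points of $\sO$ are at distance at least $1$. For $\vartheta\in K_\R$ put
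$$\nu_K(\vartheta)=\#\{(\xi,\xi')\in\sO^2:|\xi|\le N,\ |\xi\vartheta-\xi'|\le1/(3N)\}.$$
The determinant of two such pairs has all conjugates at most $2/3$ in absolute value, so it vanishes. The pairs thus lie in a real subspace of dimension $g$. The box principle in this subspace gives a constant $C_0$ such that, for $0<X\le N$,
\begin{equation}\label{eq:box}
\nu_K(\vartheta)\ge(C_0N/X)^g\ \Longrightarrow\ \vartheta\in E_\xi\text{ for some }\xi\in\sO,\ 0<|\xi|\le X,
\end{equation}
where $E_\xi=\{\vartheta:{\rm dist}(\xi\vartheta,\sO)\le X/N^2\}$. In particular $\nu_K\ll N^g$. There are $O(X^g)$ such $\xi$, and each $E_\xi$ has measure $O((X/N^2)^g)$ in $K_\R/\sO$. Summing over dyadic $X$ gives
\begin{equation}\label{eq:L2}
\int\nu_K^2\ll H^C\log N
\end{equation}
over any region of diameter $H^C$.

{\it Step 2: Weyl differencing.} Let $K=\Q(\theta)$ and $K'$ be the fields defined by $Z_D$ and $Z_{D'}$. They are totally real because $W$ is definite. We use the order $\Z[c\theta]$, and likewise for $K'$. Take as coordinates $\alpha=\beta(1)$ and the restriction $\beta_0$ of $\beta$ to the multiples of $y+2$. Through the trace forms, $\beta_0$ corresponds to points $\vartheta\in K_\R$ and $\vartheta'\in K'_\R$.

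Weyl differencing (\cite[\S2]{Bi62}) bounds $|f|^2$ by $H^CN^{2n+\eps}$ times the number of $\mathbf x\in\Z^{2n}$, $|\mathbf x|\le N$, whose image under the Hessian of $\beta\circ Q$ is within $1/N$ of $\Z^{2n}$. This is a number of lattice points in a symmetric convex body. It changes by a factor at most $H^C$ if we dilate the body by $H^C$ or pass to a commensurable lattice with indices at most $H^C$. By \eqref{eq:R}, the quadratic part of $F_D$ is $\frac12(z_-,z_-)Z_D$ plus the multiple of $y+2$ whose value at $\theta$ is $\sN(z_0)$. Diagonalizing the forms on $W_-$ over $\Q$ and on $W_0$ over $K$, and doing the same for $D'$, we get
$$|f|\ll H^CN^{n+\eps}\,\nu\nu'(\nu_1\nu_1')^{k/2},$$
where $\nu=\nu_K(\vartheta)$, $\nu'=\nu_{K'}(\vartheta')$, $\nu_1=\nu_\Q(\beta(Z_D))$ and $\nu_1'=\nu_\Q(\beta(Z_{D'}))$. Since $Z_D(-2)Z_{D'}(-2)\ne0$, \eqref{eq:L2} gives
\begin{equation}\label{eq:means}
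\int\nu_1\nu_1'\,d\alpha\ll H^C\log N\ \text{ for each }\beta_0,\qquad\int\nu\nu'\,d\beta_0\ll H^C\log N.
\end{equation}
The remaining factor $(\nu_1\nu_1')^{k/2-1}$ is $O(N^{k-2})$, and $n+k-2=2n-2m$. Put $P_1=P^{1/(20r)}$. Where $\min(\nu_1,\nu_1')<C_0N/P_1$ we gain a factor $P_1^{-1/2}$, because $k\ge3$. This agrees with \eqref{eq:minor}.

{\it Step 3: the rest of $\mathfrak m(P)$.} For the remaining $\beta$, \eqref{eq:box} gives an integer $1\le t\le P_1^2$ such that $t\beta(Z_D)$ and $t\beta(Z_{D'})$ are within $P_1^2/N^2$ of integers. The polynomial $Z_{D'}(-2)Z_D-Z_D(-2)Z_{D'}$ is a nonzero multiple of $y+2$. Hence there is a nonzero $\omega\in\sO$, independent of $\beta$, with $|\omega|\le H^C$ and
\begin{equation}\label{eq:slab}
{\rm dist}\big(t\,{\rm Tr}(\omega\vartheta),\Z\big)\le H^C/N.
\end{equation}
Suppose that $\nu\ge(C_0N/X)^r$. By \eqref{eq:box}, $\beta_0$ is within $H^CX^r/N^2$ of a rational point of denominator $\le H^CX^r$. The approximation of $\beta(Z_D)$ then gives one of $\alpha$. As $\beta\in\mathfrak m(P)$, we must have
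$$X\ge X_0:=H^{-C}(P/P_1^2)^{1/r}.$$

Fix $X$ and $t$. Among the $\xi$ in \eqref{eq:box}, only $O(X^{r-1/2})$ have a conjugate of absolute value $\le X^{1/2}$. For any other $\xi$, let $j$ be the order of the character $t\,{\rm Tr}(\omega\,\cdot)$ on $\xi^{-1}\sO/\sO$. Then $jt\omega/\xi$ lies in the trace dual of $\sO$, and taking norms gives $j\ge X^{1/2}/(H^CP_1^2)$. The set $E_\xi$ is invariant under translation by $\xi^{-1}\sO$. So the proportion of $E_\xi$ on which \eqref{eq:slab} holds is $O(1/j+H^C/N)$.

We now sum over $\xi$, $t$ and dyadic $X\ge X_0$. The set where $\nu=O(1)$ is handled by \eqref{eq:slab} alone. We find that the integral of $\nu^2$ over the $\beta_0$ in question is $O(H^CP_1^4X_0^{-1/2}\log N)$. By the Cauchy--Schwarz inequality we gain a factor $P_1^2X_0^{-1/4}\le H^CP^{-1/(8r)}$ in \eqref{eq:means}. This proves \eqref{eq:minor}. The hypothesis on the Jacobian has not been used so far.

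{\it Step 4: major arcs.} Let $\Sigma(b/q)$ be the mean of $\exp(2\pi i\,b(Q(\mathbf x))/q)$ over $\mathbf x$ modulo $q$, and let $I(\zeta)=\int\varphi\exp(2\pi i\,\zeta(Q_N))\,d\mathbf x$. For $q,|\zeta|\le2P$, splitting into residue classes gives
\begin{equation}\label{eq:major}
f(b/q+\zeta/N^2)=N^{2n}\big(\Sigma(b/q)I(\zeta)+O(H^CP^2/N)\big).
\end{equation}
First apply \eqref{eq:minor} and \eqref{eq:major} with a fixed nonnegative bump function $\varphi$, and with $N$ a large fixed power of $HP$. The arcs $|\zeta|\le H^{-C}$ around the reduced fractions with $P<q\le2P$ are disjoint and lie in $\mathfrak m(P)$, and $|I|\gg1$ on them. Therefore
$$\sum_{P<q\le2P}\ \sum_{(b,q)=1}|\Sigma(b/q)|\ll H^CP^{-1/(80r)}.$$
So the singular series converges absolutely to $\mathfrak S$, with a power saving in its tail. For the given $\varphi$, integration by parts yields $I(\zeta)\ll H^C(1+|\zeta|)^{-m-1}$, and $\int I=\mathfrak J$. The proposition follows from \eqref{eq:minor} and \eqref{eq:major} with $P=N^{1/(4m+6)}$.
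\end{proof}

\subsection{A family of isometries}
We need Ekedahl's sieve in the following uniform form (\cite[Lemma 2.1]{BH21}). Consider polynomials in $\Z[x_1,\dots,x_s]$ of bounded degree and of height $\le H$, with no common factor. The proportion of integer points of $[-B,B]^s$ at which their values have a common prime factor $>P$ is
\begin{equation}\label{eq:sieve}
O\Big(\frac{\log(BH)}{P\log P}+\frac{\log(BH)}B\Big).
\end{equation}

Call $D\in A\cap G$ {\it $w$-good} if $\Delta(D)\ne0$, $Z_D$ is irreducible over $\Q$, and the polynomial $\delta(D,\cdot)$ is nonzero modulo every prime $\ell>w$. For a pair $D,D'$ put $\Delta_2=\Delta(D)\Delta(D')\Res(Z_D,Z_{D'})$. Given a constant $C_1\ge1$, and assuming $\Delta_2\ne0$, put
$$\sE(D,D')=\prod_{\ell>w,\ \ell\mid\Delta_2}(1+C_1\ell^{-1/2})\prod_{\ell>w,\ \ell\mid\gcd(\Delta(D),\Delta(D'))}C_1.$$

\begin{proposition}\label{prop:family}
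Fix $C_1$ and a nonempty open set $\sZ$ of monic real polynomials of degree $r$ with simple roots in $(-2,2)$. There is a constant $C_2$ such that the following holds for all large $w$. Let $g\in A\cap G$ with $c(g)\ne0$, and let $q_0$ be a power of $w!$. Then for all large $B$ there is a random element $D\in A\cap G$ such that
\begin{itemize}
\item[1)] $D$ is $w$-good, has height $B^{O(1)}$, and satisfies $D\equiv g\bmod q_0$ and $Z_D/c(D)\in\sZ$;
\item[2)] each double coset $u(\Lambda')D_1u(\Lambda')$ has probability $O(c(D_1)^{-r-1/2}B^{-1})$;
\item[3)] for an independent copy $D'$, one has $\E\big(\sE(D,D')1_{\Delta_2\ne0}\big)\le1+C_2w^{-1/3}$.
\end{itemize}
The implied constants in {\rm1)} and {\rm2)} may depend on $w,g,q_0$.
\end{proposition}

\begin{proof}
Choose a prime $\ell_0>w$ not dividing $c(g)$. Reflections generate the orthogonal group over $\F_{\ell_0}$. So by Lemma \ref{lem:step}, after multiplying $g$ by an even number of factors $u(b)\iota$ with $b\in2q_0\Lambda'$, we may assume that $\ell_0\nmid\Delta(g)$ and that $Z_g$ is irreducible modulo $\ell_0$. Let $q_1$ be a large power of $q_0\ell_0$. The series $\sum|b|^{-2r-1}$ over $q_1\Lambda'\setminus\{0\}$ diverges. Hence there is a finite subset $\Xi$ with $\sum_{b\in\Xi}(c_0|b|^2)^{-r-1/2}\ge2$. (This is the mechanism of Beardon's bound \cite{Be68} for groups with a cusp.) Put
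$$D=g\prod_{i=1}^{2j+2t}u(b_i)\iota,\qquad j=\lceil\log B\rceil,$$
where $t$ is a large even constant depending only on the data of \S\ref{ss:setting}. The $b_i$ are independent. The first $2j$ are taken from $\Xi$ with probabilities proportional to $|b|^{-2r-1}$. The last $2t$ are uniform among the nonzero points of $q_1\Lambda'$ with $|b|\le B$. Then $D\equiv g\bmod q_0\ell_0$, so $\Delta(D)\ne0$ and $Z_D$ is irreducible.

As $q_1$ is large, Lemma \ref{lem:step} shows that after each step $|v''|$ is less than half the minimal length of $\Lambda'$, and that $c(D)\le c(g)\prod c_0|b_i|^2$. The double coset of $D$ determines $v''$ modulo $\Lambda'$, hence $v''$ itself. This determines the last $z$, hence the last $b_i$ and the previous $v''$, and so on. Distinct words therefore give distinct double cosets. A word has probability $O(4^{-j}\prod(c_0|b_i|^2)^{-r-1/2})$, which gives 2).

The last $2t$ steps multiply $M$ by $2t$ reflections, whose directions become independent and uniform as $B\to\infty$. The law of such a product has full support in $\SO(W'_\R)$. By compactness, $Z_D/c(D)\in\sZ$ with probability at least some $p_0>0$, which depends only on $\sZ$ and $t$.

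Now fix the first $2j$ letters and write $D=D_0\Pi(\mathbf b)$, where $\Pi:(W')^{2t}\to\SO(V')$. The groups $u(W')$ and $\iota u(W')\iota$ generate $\SO(V')$. So each half of the product $\Pi$ is dominant, and $\Pi$ is smooth wherever one of the two halves is. Thus $\Pi$ is smooth outside a set of codimension $2$, also modulo every $\ell>w$. Consequently, modulo each $\ell>w$ other than $\ell_0$, the functions $\Delta$ and $\Delta_2$ are nonzero polynomials in the last letters, and $D\in\sB$ is a condition of codimension at least $2$ (Lemma \ref{lem:codim}). All degrees are bounded independently of $D_0$ and $w$.

For large $B$, a residue class of $\mathbf b$ to a modulus $\le B^{1/2}$ prime to $q_1$ has at most twice the uniform probability. Using this for $\ell\le B^{1/2}$ and \eqref{eq:sieve} for larger $\ell$, we see that $D$ fails to be $w$-good with probability $O(\sum_{\ell>w}\ell^{-2})+o(1)$. So the event described in 1) has probability at least $p_0/2$. We shall condition on it, which preserves 2).

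For 3), it suffices to prove $\E((\sE-1)1_{\Delta_2\ne0})\ll w^{-1/3}$ before conditioning, with a constant independent of $w$. Let $\sE_1,\sE_2$ be the two products in $\sE$. We have $\sE-1\le(\sE_1^2-1)+(\sE_2^2-1)$, and squaring only changes $C_1$, so we may treat them separately. The prime $\ell_0$ contributes a factor $1+O(w^{-1/2})$ and can be omitted. Expand $\sE_i-1$ as a sum over squarefree integers $a>w$. If $a\le B^{1/2}$, then $a$ divides $\Delta_2$ with probability $O(a^{-1+\eps})$, and divides both $\Delta(D)$ and $\Delta(D')$ with probability $O(a^{-2+\eps})$. These terms contribute $O(w^{-1/3})$.

It remains to treat $a>B^{1/2}$. The integers $\Delta_2$ and $\Delta(D)$ have $O(B^\eps)$ divisors, so these terms contribute $O(B^{-1/4+\eps})$ to $\sE_1$. For $\sE_2$, fix $D$ and $a\mid\Delta(D)$. Then $a$ has a divisor in $(B^{1/4},B^{1/2}]$ or a prime factor $>B^{1/2}$. In both cases $a\mid\Delta(D')$ has probability $O(B^{-1/4+\eps})$, in the second by the Schwartz--Zippel bound. So these terms tend to $0$ as $B\to\infty$.
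\end{proof}

\section{Proof of Theorems \ref{thm:positive}, \ref{thm:singular} and \ref{thm:super}}

We first prove a local-global statement in the setting of \S\ref{ss:setting}. Call a monic $R\in\Z[y]$ {\it realized} if $R=F_D(v)$ with $D\in A\cap G$ and $v\in\Lambda$. By \eqref{eq:char}, $x^mR(y)$ then divides the characteristic polynomial of an element of $A$, whose other eigenvalues are $\pm1$.

\begin{definition}
A monic $R_0\in\prod_{\ell\le w}\Z_\ell[y]$ of degree $m$ is {\it attainable} if $R_0=F_D(v)$, where $D$ lies in the closure of $A\cap G$ in $\prod_{\ell\le w}{\rm O}(L_\ell)$, $v\in\prod_{\ell\le w}\Lambda_\ell$, and at each $\ell\le w$ the numbers $\delta(D,v)$, $Z_D(2)$ and $F_D(v_1)(-2)$ are nonzero.
\end{definition}

\begin{theorem}\label{thm:lattice}
Every point of $\sR$ has a neighborhood $\sU$ and a constant $C_3$ with the following property. Let $w$ be large, let $R_0$ be attainable, and let $q$ be a power of $w!$ which is large in terms of $R_0$. Then for every smooth $\psi\ge0$ with compact support in $\sU$, as $T\to\infty$,
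$$\sum_{\substack{R\equiv R_0\bmod q\\R\text{ realized}}}\psi(\widetilde R)\ \ge\ \big(1-C_3w^{-1/3}-o(1)\big)\,q^{-m}T^m\int\psi.$$
\end{theorem}

\begin{proof}
For a pair $(D,v)$ put $R_1=F_D(v_1)$, $S_1=x^mR_1(y)$ and $\gamma_1=Du(v_1)|_{V'}$. By \eqref{eq:char} and \eqref{eq:shift}, $\gamma_1$ has characteristic polynomial $(x-1)S_1$, and
\begin{equation}\label{eq:cyclic}
(e,(x-\gamma_1)^{-1}e)=\frac{(x+1)x^rZ(y)}{(x-1)S_1},\qquad\Res(R_1,Z)=\Res(R,Z).
\end{equation}
If $\delta\cdot Z(2)R_1(-2)\ne0$, this fraction is reduced, so $e$ is a cyclic vector for $\gamma_1$.

{\it Step 1: the real place.} Choose $\sU$ and an open set $\sZ$, both relatively compact, so that the roots $\alpha_i$ of any element of $\overline\sU\subset\sR$ and the roots $y_i$ of any element of $\overline\sZ$ satisfy
$$-2<\alpha_1<y_1<\dots<\alpha_r<y_r<2.$$
Let $Z_D/c\in\sZ$. Decomposing $z$ along the eigenspaces of $Y$ turns \eqref{eq:R} into
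$$\frac{cR}{(y+2)Z}=1-\frac c2\Big(\frac{|z_-|^2}{y+2}+\sum_{i=1}^r\frac{|z_i|^2}{y-y_i}\Big),\qquad z_-\in\R^k,\ z_i\in\R^2.$$
If $\widetilde R\in\sU$ and $T$ is large, interlacing shows that this equation prescribes positive values $|z_-|^2,|z_i|^2\asymp T/c$. So $F_D$ is a submersion onto this region. It carries Lebesgue measure, normalized by $\Lambda$, to a density $J_D(R)$ proportional to $|R(-2)|^{k/2-1}$, with
\begin{equation}\label{eq:J}
J_D(R)\asymp T^{k/2-1}c^{-r-k/2}.
\end{equation}

{\it Step 2: the primes $\ell\le w$.} Write $R_0=F_{D_*}(v_*)$ as in the definition. By Lemma \ref{lem:submersion} and the inverse function theorem, there is a small ball around $v_*$ such that, for all $D$ near $D_*$, the map $F_D$ carries its Haar measure to the Haar measure of one fixed coset of a lattice, containing $R_0$. We may assume that on these neighborhoods the valuation of $\delta$ and the content of $Z_D$ are constant, and that $L'_\ell$ has a constant expression in the basis $e,\gamma_1e,\dots,\gamma_1^{2m}e$.

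Choose $g\in A\cap G$ and $q_0$ so that every $D\equiv g\bmod q_0$ is this close to $D_*$. Since $Z_g\ne0$, we have $ge\ne e$, hence $c(g)>0$. Let $\sV_{D,\ell}$ be the part of the ball where $F_D\equiv R_0\bmod q$. For large $q$ its measure is positive and independent of $D$, and $F_D$ distributes it uniformly on the class of $R_0$.

{\it Step 3: the primes $\ell>w$.} Let $D$ be $w$-good. Put $\sV_{D,\ell}=\Lambda_\ell$ if $\ell\nmid\Delta(D)$, and $\sV_{D,\ell}=\{v:\ell\nmid\delta(D,v)\}$ otherwise. Let $\sigma_{D,\ell}$ be the density of the image under $F_D$ of the uniform probability measure on $\sV_{D,\ell}$. In this step the implied constants do not depend on $w$.

If $\ell\mid\Delta(D)$, then $\sV_{D,\ell}$ has measure at least $1/2$. Lemma \ref{lem:submersion}, Hensel's lemma and B\'ezout's theorem give $\sigma_{D,\ell}\ll1$.

If $\ell\nmid\Delta(D)$, we use \eqref{eq:split}. The values of a unimodular form of rank $k\ge3$ have density $1+O(1/\ell)$ everywhere. The values of a unimodular binary form over an unramified ring with residue field $\F_s$ have density
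$$(1-\chi/s)(1+\chi+\dots+\chi^i),\qquad\chi=\pm1,$$
at the elements of valuation $i$. Let $E_D$ be the set of $R$ for which $R(\theta)$ is not a unit. We conclude that $\sigma_{D,\ell}=1+O(1/\ell)$ outside $E_D$, and that $\int_{E_D}(1+\sigma_{D,\ell})^8\ll1/\ell$. In particular $\|\sigma_{D,\ell}-1\|_2\ll\ell^{-1/2}$.

Now $\langle\sigma_{D,\ell},\sigma_{D',\ell}\rangle=1+\langle\sigma_{D,\ell}-1,\sigma_{D',\ell}-1\rangle$. This is always $O(1)$, and it is $1+O(\ell^{-1/2})$ unless $\ell$ divides both $\Delta(D)$ and $\Delta(D')$. If $\ell\nmid\Delta_2$, then $E_D$ and $E_{D'}$ are given by unions of hyperplanes over $\overline\F_\ell$ with none in common. So $E_D\cap E_{D'}$ has measure $O(\ell^{-2})$, and H\"older's inequality gives $1+O(\ell^{-3/2})$. Thus, for a suitable $C_1$,
\begin{equation}\label{eq:product}
\prod_{\ell>w}\langle\sigma_{D,\ell},\sigma_{D',\ell}\rangle\le\big(1+O(w^{-1/2})\big)\,\sE(D,D').
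\end{equation}

{\it Step 4: the moments.} Let $D$ be the random element of Proposition \ref{prop:family} with $B=T^\eta$, where $\eta>0$ is small in terms of all previous choices. From now on implied constants may depend on these choices. Let $\sV_D$ be the set of $v\in\Lambda$ lying in every $\sV_{D,\ell}$. It is a union of residue classes to a modulus $B^{O(1)}$, and it has density $\pi_D\gg T^{-\eps}$. Put
$$\mu_D(R)=\frac{\#\{v\in\sV_D:F_D(v)=R\}}{\pi_DJ_D(R)}.$$
Comparing sums with integrals in each residue class, we get uniformly in $D$
\begin{equation}\label{eq:first}
\sum_R\psi(\widetilde R)\mu_D(R)=(1+o(1))\,T^m\int\psi.
\end{equation}

Suppose that $Z_D$ and $Z_{D'}$ are not proportional. They are irreducible, so $\Delta_2\ne0$. Split $\sV_D\times\sV_{D'}$ into residue classes and apply Proposition \ref{prop:circle} to each, with $N=\sqrt T$, $H=B^{O(1)}$ and the weight
$$T^{k-2}\,\frac{\psi(\widetilde R)}{J_D(R)}\,\frac{\psi_1(\widetilde R')}{J_{D'}(R')},\qquad R=F_D(v),\quad R'=F_{D'}(v').$$
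Here $\psi_1$ is supported in $\sU$ and equals $1$ on the support of $\psi$. The hypotheses hold by Step 1. Adding the main terms over the residue classes gives, uniformly,
\begin{equation}\label{eq:second}
\sum_R\psi(\widetilde R)\mu_D(R)\mu_{D'}(R)=T^m\Big(q^m\prod_{\ell>w}\langle\sigma_{D,\ell},\sigma_{D',\ell}\rangle\int\psi+o(1)\Big).
\end{equation}

We now delete from $\sV_D$ the $v$ with $R_1(-2)=0$. They lie on a hyperplane. So \eqref{eq:first} still holds, and \eqref{eq:second} holds as an upper bound.

The content of $Z_D$ is independent of $D$, by Step 2 and because $D$ is $w$-good. As $c>0$, proportional polynomials $Z_D,Z_{D'}$ are therefore equal. These pairs are handled by the following lemma.

\begin{lemma}\label{lem:diagonal}
For every $Z$ and every $R$ with $\widetilde R\in\sU$, we have $\E\big(1_{Z_D=Z}\,\mu_D(R)\big)\ll T^\eps/B$.
\end{lemma}

\begin{proof}
Consider the pairs $(D,v)$ with $Z_D=Z$, $v\in\sV_D$ and $F_D(v)=R$.

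We first count the possible $(R_1,v_2)$. By Zassenhaus' formula \cite{Za62}, the spinor norm of $\gamma_1$ is the square class of $\det((1+\gamma_1)/2)$. It equals the spinor norm of $D|_{L'}$, which lies in a finite set. Also $R_1$ has bounded denominators, by \eqref{eq:shift}. Hence $R_1(-2)=\kappa a^2$, where $\kappa$ lies in a finite set and $a\ll\sqrt T$ is an integer. After clearing denominators, \eqref{eq:shift} gives $\kappa a^2\equiv R(-2)$ modulo $Z(-2)$. By the definition of $\sV_D$, the integer $\gcd(R(-2),Z(-2))$ is bounded. So $a$ lies in $O(T^\eps)$ classes modulo $|Z(-2)|\asymp c$. Given $\kappa$ and $a$, the polynomial $R_1$ and the number $|v_2|^2\ll T/c$ are determined, and $v_2$ lies in a fixed lattice of rank $k-1\ge2$. The number of $(R_1,v_2)$ is thus
\begin{equation}\label{eq:pairs}
\ll T^\eps\,\frac{\sqrt T}c\Big(\frac Tc\Big)^{(k-3)/2}=T^{k/2-1+\eps}c^{-(k-1)/2}.
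\end{equation}

Now fix $R_1$. By \eqref{eq:cyclic}, the vector $e$ is cyclic, and the quadratic space $V'$ together with $\gamma_1$ and $e$ is determined up to isomorphism. We count the possible positions of $L'$ in it. For $\ell\le w$ there is only one, by Step 2. For $\ell>w$, the lattice $L'_\ell$ is $\gamma_1$-stable and lies between $\Z_\ell[\gamma_1]e$ and its dual. By \eqref{eq:cyclic}, it corresponds to an ideal of the finite ring
$$\Z_\ell[x]\big/\big((x-1)S_1,\ (x+1)x^rZ(y)\big).$$
If $\ell\nmid\Delta(D)$, the second generator defines an \'etale $\Z_\ell$-algebra. If $\ell\mid\Delta(D)$, then $\Res(R_1,Z)$ is a unit, and the ring is a quotient of $\Z_\ell[x]/(x^2-1)$. In both cases it is a quotient of a product of at most $2m$ discrete valuation rings. The product over $\ell$ of the orders of these rings is $T^{O(1)}$. By the divisor bound there are $O(T^\eps)$ positions of $L'$.

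Two pairs giving the same position have elements $\gamma_1$ which are conjugate under the stabilizer of $e$ in ${\rm O}(L')$. This group contains $u(\Lambda')$ with finite index, so $\gamma_1$ lies in one of $O(T^\eps)$ conjugacy classes under $u(\Lambda')$. As $\Lambda'$ has finite index in the projection of $\Lambda$ to $W'$, each class confines $D$ to $O(1)$ double cosets. Moreover, $D$ and the class determine $v_1$. Indeed, if $u(b)$ conjugates $Du(v_1)$ into $Du(W')$, then $u(b)$ fixes $De$, and so $b=0$.

Multiplying \eqref{eq:pairs} by the bound of Proposition \ref{prop:family} 2) and dividing by \eqref{eq:J} proves the lemma.
\end{proof}

Put $\mu=\E\mu_D$. It is supported on realized polynomials congruent to $R_0$ modulo $q$. By Lemma \ref{lem:diagonal} and \eqref{eq:first}, the pairs with $Z_D=Z_{D'}$ contribute $o(T^m)$ to $\sum\psi\mu^2$. By \eqref{eq:product}, \eqref{eq:second} and Proposition \ref{prop:family} 3),
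$$\sum_R\psi(\widetilde R)\mu(R)^2\le\big(1+C_3w^{-1/3}+o(1)\big)\,q^mT^m\int\psi,$$
with $C_3$ independent of $w$, $R_0$ and $q$. Together with \eqref{eq:first} and the Cauchy--Schwarz inequality, this proves Theorem \ref{thm:lattice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $L=\NS(X)$, let $A$ be the image of $\Aut(X)$, and let $e$ be the class of the fibration. By Lemma \ref{lem:eichler} and facts (a) and (c) of \S\ref{ss:k3}, we are in the setting of \S\ref{ss:setting}, for any choice of $W'$. Proposition \ref{prop:family} with $g=\iota$ gives $D\in A\cap G$ with $\Delta(D)\ne0$. By \eqref{eq:split}, $F_D(v)$ is attainable for general $v\in\Lambda$. Apply Theorem \ref{thm:lattice} with one $\sU$ and one $w$ such that $C_3w^{-1/3}<1$. By \S\ref{ss:salem}, $\delta_d(X)>0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:singular} and \ref{thm:super}]
Let $L=\NS(X)$, let $A$ be the image of $\Aut(X)$, and let $h,e,\tilde e$ be as in Lemma \ref{lem:classes}. We have $2\le m\le8$ if $X$ is singular, and $2\le m\le9$ if $X=X(p)$. By Lemma \ref{lem:eichler} and facts (b) and (c), $A$ contains $\iota$ and all integral Eichler transformations attached to $e$ and $\tilde e$. We take $\Lambda=(L\cap e^\perp)/\Z e$.

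We first choose $V'$. Let $\Sigma$ be a finite set of primes containing the divisors of $210\det L$ and the primes too small for Lemma \ref{lem:step} ii). We take $V'$ to be spanned by $h,e,\tilde e$ and $2m-2$ further vectors of $L$. By Lemma \ref{lem:classes}, congruence conditions on these vectors ensure that $L'_\ell\supset U^m$ for $\ell\in\Sigma$. Modulo $\ell\notin\Sigma$, the condition that the Gram matrix have corank at least $2$ has codimension at least $2$. Indeed, this holds for the linearly dependent tuples, and the Gram map is smooth on the independent ones. By Ekedahl's sieve we can therefore also arrange that $L'_\ell$ contains a unimodular sublattice of rank $2m$ for every $\ell\notin\Sigma$.

Let $\Gamma_\ell$ be the group generated by the $u_a(v)$ with $a\in\{e,\iota e,\tilde e,\iota\tilde e\}$ and $v\in L'_\ell\cap a^\perp$. It is normalized by $\iota$. By the Chinese remainder theorem, the closure of $A\cap G$ contains $\prod_{\ell\le w}\iota\Gamma_\ell$. The next lemma removes all local obstructions.

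\begin{lemma}\label{lem:local}
Let $R\in\Z_\ell[y]$ be monic of degree $m$ with $R(-2)\ne0$. Then $R=F_D(v)$ for some $D\in\iota\Gamma_\ell$ and $v\in\Lambda_\ell$ such that $\delta(D,v)$, $Z_D(2)$ and $F_D(v_1)(-2)$ are nonzero.
\end{lemma}

\begin{proof}
Suppose first that $\ell\notin\Sigma$. Then $\Lambda_\ell$ is unimodular, and $\Lambda'_\ell$ contains a unimodular sublattice $W_0$ of rank $2r$. Start from $\iota$ and apply Lemma \ref{lem:step} i) an even number of times, with vectors $z\in W_0$ of unit square. In this way $M|_{W_0}$ can be made any element of $\SO(W_0)$ modulo $\ell$. By Lemma \ref{lem:step} ii) we find $D$ for which $\Delta(D)$ and $\Res(R,Z_D)$ are units. Both equations \eqref{eq:split} are then solvable, since a unimodular binary form represents all units and a unimodular form of rank $k\ge3$ represents everything. A small perturbation of $z_-$ on its quadric gives $F_D(v_1)(-2)\ne0$.

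Now let $\ell\in\Sigma$. If $\ell\ne3$, then $P=\langle e,\iota e\rangle$ is a hyperbolic plane over $\Z_\ell$. The involution $\iota$ exchanges its isotropic lines and is $-1$ on $P^\perp$. If $\ell=3$, the same is true of $\langle\tilde e,\iota\tilde e\rangle$. In that case $(e,\tilde e)$ is a unit, so some $u_{\tilde e}(v)\in\Gamma_3$ moves $\iota\tilde e$ to a unit multiple of $e$, and we transport the plane and $\iota$ by it. In all cases we get a hyperbolic plane $P\ni e$ and an element of $\iota\Gamma_\ell$ which exchanges its isotropic lines and is $-1$ on $P^\perp$. Moreover, $\Gamma_\ell$ contains the Eichler transformations of $L'_\ell$ attached to both lines.

By cancellation of hyperbolic planes, $P$ extends to a copy of $U^m$ in $L'_\ell$, whose complement in $L_\ell$ is $U^{9-m}\oplus(L_0)_\ell$. On this complement $\frac12(v,v)$ takes every value in $\Z_\ell$. This is clear for $m\le8$. For $m=9$ it is the surjectivity of the reduced norm on a local maximal order.

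Taking commutators, we see that $\Gamma_\ell$ contains all root groups of $\SO(U^m)$, and hence representatives of the Weyl group of type $D_m$. So $\iota\Gamma_\ell$ contains an element $D$ which is $-1$ on $(U^m)^\perp$ and permutes the $2m$ coordinate lines of $U^m$ cyclically. (This is a form of Steinberg's cross-section \cite{St65}.) The vectors $D^ie$, for $i$ modulo $2m$, form a basis of $U^m$, and $(D^ie,D^je)$ is a fixed unit $\zeta$ if $i-j\equiv m$, and $0$ otherwise. Thus $Z_D=\zeta$. Let
$$v=\sum_{i=1}^{r}t_iD^ie+v_\perp,\qquad t_i\in\Z_\ell,\quad v_\perp\in(U^m)^\perp.$$
Put $[a,b]=(a,(x-D)^{-1}Db)$. Since $u(v)-1$ has rank at most $2$,
$$\frac{\det(x-Du(v))}{\det(x-D)}=(1-[e,v])(1+[v,e])+[e,e]\big([v,v]+\tfrac12(v,v)\big).$$
Here $[D^ie,D^je]=\zeta x^{m-i+j}/(x^{2m}-1)$ for $0\le i,j\le r$. Substituting gives
$$F_D(v)=(y+2)\,\frac{x^m-x^{-m}-\zeta\sum_{i=1}^rt_i(x^i-x^{-i})}{x-x^{-1}}+\frac\zeta2(v_\perp,v_\perp).$$
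The fraction runs through all monic polynomials in $y$ of degree $r$, and the last term runs through $\Z_\ell$. So $R=F_D(v)$ for a suitable $v$, and $\delta=\zeta^mR(-2)\ne0$. A small perturbation of $v_\perp$ on its quadric gives $F_D(v_1)(-2)\ne0$.
\end{proof}

By Lemma \ref{lem:local}, almost every $R_0\in\prod_{\ell\le w}\Z_\ell[y]$ is attainable. So if $q$ is a sufficiently large power of $w!$, Theorem \ref{thm:lattice} applies to a proportion at least $1-1/w$ of the classes modulo $q$. Sum over these classes, let $T\to\infty$, and then let $w\to\infty$. We find that the sum of $\psi(\widetilde R)$ over the $R$ which are not realized is $o(T^m)$. A partition of unity on compact subsets of $\sR$, together with \S\ref{ss:salem}, gives $\delta_{2m}(X)=1$.
\end{proof}

\section{Salem numbers of degree $20$ and $22$}\label{sec:last}

In this section we show that the range of degrees in Theorem \ref{thm:super} cannot be enlarged.

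\begin{proposition}\label{prop:sharp}
Let $X$ be a K3 surface in characteristic $\ne2,3$. Then $\delta_{22}(X)=0$ and $\delta_{20}(X)<1$. If $X$ is not supersingular, then $\delta_{20}(X)=0$.
\end{proposition}

\begin{proof}
Write the characteristic polynomial of $f^*$ as $SC$, where $S$ is a Salem polynomial of degree $20$ or $22$ and $C$ is a product of cyclotomic polynomials. If $C\ne x^2-1$, then one of $\pm f^*$ does not have the eigenvalue $-1$. By Zassenhaus' formula, $S(1)$ or $S(-1)$ lies in a finite set of square classes depending only on $X$. Such $S$ have density zero.

If $C=x^2-1$, then $\deg S=20$ and $X$ is supersingular, say in characteristic $p$. The discriminant group is a non-split quadratic space over $\F_p$, of even dimension between $2$ and $20$. Over $\overline\F_p$, the map $f^*$ preserves a maximal isotropic subspace of it, because it preserves the period (\cite{Og79}). So it has determinant $1$ there. Suppose that $S\equiv gg^*\bmod p$, where $g$ is irreducible of degree $10$ and differs from its monic reciprocal $g^*$. Then the characteristic polynomial on the discriminant group is $x^2-1$ or $gg^*$. The first gives determinant $-1$. The second makes $\ker g(f^*)$ a maximal isotropic subspace over $\F_p$. Both are impossible. By \S\ref{ss:salem}, this congruence excludes a set of positive density.
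\end{proof}

\begin{remark}
\begin{itemize}
\item[i)] For large $p$, Theorem \ref{thm:positive} applies to every supersingular K3 surface $X$ in characteristic $p$. Indeed, $\NS(X)$ embeds in $\NS(X(p))$ with index a power of $p$ (\cite{RS78}). The unimodular part of $\NS(X)_p$ has rank at least $2$, so the embedding can be changed at $p$ to contain the class $h$ of Lemma \ref{lem:classes}. Then $h$ and the primitive multiple of $e$ are orthogonal to no root, and each can be made nef by the Weyl group. This is the comparison idea of \cite{Yu18}. Hence $\delta_d(X)>0$ for $d=4,\dots,18$.
\item[ii)] Our proof gives no rate of convergence, and it does not decide whether the exceptional sets are finite.
\item[iii)] We do not know whether some complex K3 surface has $\delta_{18}(X)=1$. This is the case $k=2$, in which Step 2 of Proposition \ref{prop:circle} gives no saving.
\end{itemize}
\end{remark}

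\end{document}
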